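\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Theta functions and generalized Lam\'e operators]{Theta Functions with Vanishing Conditions and Integrability of Generalized Lam\'e Operators}
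\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Chalykh, Etingof and Oblomkov that every generalized Lam\'e operator is algebraically integrable. These are the Schr\"odinger operators on an abelian variety whose potential has poles on non-isotropic hyperplanes, with trivial local monodromy. The conjecture was known for operators that are already known to be completely integrable. We construct the commuting operators from the local conditions alone. The proof is based on a projective variety of theta functions obeying a vanishing condition, whose divisor at infinity is shown to have self-intersection number one.
\end{abstract}

\maketitle

\section{Introduction}

Hermite solved the Lam\'e equation $-\psi''+m(m+1)\wp(x)\psi=E\psi$, $m\in\Z_{>0}$, by products of an exponential and a ratio of theta functions. Behind his solution is a differential operator of odd order that commutes with the Lam\'e operator. Gesztesy and Weikard \cite{GW} showed that the existence of such an operator is decided at the poles: an elliptic potential in one variable admits one exactly when all eigenfunctions are meromorphic. In $n$ variables the corresponding property is the {\em algebraic integrability} of Chalykh and Veselov \cite{CV}. It asks for $n$ independent commuting operators, as in complete integrability, and for one more that separates their joint eigenfunctions.

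Chalykh, Etingof and Oblomkov \cite{CEO} introduced {\em generalized Lam\'e operators}. They have the form $-\Delta+\sum_\alpha c_\alpha\wp(\alpha(x))$, with affine functions $\alpha$, and have trivial local monodromy around each hyperplane of poles. These authors conjectured that all such operators are algebraically integrable. Using results of Braverman, Etingof and Gaitsgory \cite{BEG}, they proved this under the assumption of complete integrability. Their theorem covers the elliptic Calogero--Moser operators of root systems with integer multiplicities, whose commuting operators are provided by \cite{Cherednik}. They also treated the known two-dimensional examples. For other potentials the commuting operators have had to be found case by case, see for instance \cite{Kh}. For rational potentials there is a general construction \cite{C98,CFV}, see also \cite{BC} and the survey \cite{C08}. It rests on lowering the degree of a polynomial and does not carry over to the elliptic case. To our knowledge the conjecture has remained open for every $n\geq2$.

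Our main result, Theorem~\ref{th-main}, is a proof of this conjecture in all dimensions, on an arbitrary abelian variety. More precisely, we show that the differential operators commuting with a generalized Lam\'e operator form a commutative algebra of rank one. Its field of fractions is the function field of an $n$-dimensional projective variety $Y$ of Bloch functions.

The method is adapted from the work of Felder, Rim\'anyi and Varchenko \cite{FRV} on elliptic stable envelopes. They consider bundles of theta functions depending on a dynamical parameter and cut them down by a vanishing condition. To prove uniqueness \cite[Appendix~A]{FRV}, they show that the prescribed zeros exhaust the degree, so that only a section of a line bundle of degree zero is left. In our setting the dynamical parameter is a Bloch multiplier, and the vanishing condition also depends on a momentum. We observe that at infinite momentum, in a generic direction, the vanishing condition exhausts the degree in the same way. Thus $Y$ has a single reduced point at infinity in each generic direction. This fact turns rational functions on $Y$ into quotients of scalar differential operators. We then use the formal self-adjointness of the Schr\"odinger operator to remove the denominators.

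Several other ingredients come from earlier work. The invariance of the vanishing condition under the Schr\"odinger operator is due to Chalykh \cite{C98}. Theta functions obeying it were used in \cite{CEO} to compute Bloch eigenfunctions; see also \cite{FV} for type $A$. The inductive construction of formal Bloch functions is modelled on Krichever's wave solutions \cite{Kr}. The module of Section~\ref{ss-module} is a Baker--Akhiezer module in the sense of Nakayashiki \cite{N} and Rothstein \cite{R}.

\subsection*{Notation}
Throughout, $V$ is a complex vector space of dimension $n$ with a non-degenerate symmetric bilinear form $(\ ,\ )$. We write $\partial_1,\dots,\partial_n$ for the derivatives in orthonormal coordinates, $\Delta=\sum\partial_i^2$, and $\partial_\kappa=\sum\kappa_i\partial_i$ for $\kappa\in V$. We fix a lattice $\Gamma\subset V$ such that $X=V/\Gamma$ is an abelian variety. Divisors on $X$ are identified with periodic divisors on $V$. We denote by $K=\C(X)$ the field of periodic meromorphic functions and by $\cD=K[\partial_1,\dots,\partial_n]$ the ring of differential operators over $K$. Projective spaces are spaces of lines.

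\section{Generalized Lam\'e operators}

\subsection{Trivial monodromy}
An affine hyperplane $\pi\subset V$ is {\em non-isotropic} if it has a normal vector $\nu$ with $(\nu,\nu)=1$. We then write $x=y+z\nu$ with $y\in\pi$, $z\in\C$, so that $\Delta=\partial_z^2+\Delta_\pi$.

\begin{Definition}\label{def-lame}
An operator $L=-\Delta+u$, $u\in K$, is a {\em generalized Lam\'e operator} if the polar set of $u$ is a locally finite union of non-isotropic hyperplanes, and if along each of them
\begin{equation}\label{e-locus}
u=\frac{m(m+1)}{z^2}+\sum_{j\geq0}u_j(y)z^j,\qquad u_1=u_3=\dots=u_{2m-1}=0,
\end{equation}
for a positive integer $m=m_\pi$.
\end{Definition}

We set $D=\sum_\pi m_\pi\pi$ and denote its support by $|D|$. Laurent expansions in $z$ are taken near smooth points of $|D|$. The operators of \cite{CEO} are those for which $X$ is a power of an elliptic curve and $u=\sum c_\alpha\wp(\alpha(x))$.

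\begin{Example}
If $u$ is invariant under the reflection in $\pi$, all odd coefficients vanish. This accounts for the Calogero--Moser operators with integer multiplicities.
\end{Example}

\begin{Example}
Let $k,l,l'$ be positive integers with $2l+1=k(2l'+1)$. The elliptic version of the deformed $C_n$ configuration of \cite{CFV} is, after rescaling the last coordinate,
\begin{align*}
L={}&-\sum_{i<n}\frac{\partial^2}{\partial x_i^2}-k\frac{\partial^2}{\partial x_n^2}
+2k(k+1)\sum_{i<j<n,\,\pm}\wp(x_i\pm x_j)\\
&+2(k+1)\sum_{i<n,\,\pm}\wp(x_i\pm x_n)
+4l(l+1)\sum_{i<n}\wp(2x_i)+4kl'(l'+1)\wp(2x_n).
\end{align*}
Up to symmetries, the only hyperplanes not covered by the previous example are $x_i=x_n$. They have $m=1$ and normal direction $\partial/\partial x_i-k\,\partial/\partial x_n$. In the normal derivative of the regular part of $u$, the terms $\wp'(x_i\pm x_j)$ cancel in pairs. The coefficient of $\wp'(2x_i)$ is $2(2l+1)^2-2k^2(2l'+1)^2=0$. Thus \eqref{e-locus} holds.
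\end{Example}

From now on $L$ is a fixed generalized Lam\'e operator.

\subsection{Algebraic integrability}
By local solutions of a system of differential equations we mean meromorphic solutions on a connected open subset of $V$.

\begin{Definition}[cf.~\cite{CV,CEO}]\label{def-ai}
The operator $L$ is {\em algebraically integrable} if there are pairwise commuting operators $L_0,L_1=L,L_2,\dots,L_n\in\cD$ such that
\begin{enumerate}
\item[(i)] the principal symbols of $L_1,\dots,L_n$ are independent of $x$ and algebraically independent;
\item[(ii)] for generic $(E_1,\dots,E_n)\in\C^n$, the local solutions of $L_i\phi=E_i\phi$, $i=1,\dots,n$, form a finite dimensional space on which $L_0$ has simple spectrum.
\end{enumerate}
\end{Definition}

In the terminology of \cite{BEG}, these operators generate an algebra of rank one.

\subsection{Fractions of differential operators}\label{ss-fractions}
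The ring $\cD$ is a noetherian domain. It therefore has a skew field of fractions $\cS$, in which any finite set has a common left denominator and a common right denominator. The order and the principal symbol extend multiplicatively to $\cS$. The symbol $\sigma(A)$ of $A\neq0$ is a homogeneous element of $K(\kappa_1,\dots,\kappa_n)$ of degree $\ord A$. The formal adjoint $*$, which fixes $K$ and sends $\partial_i$ to $-\partial_i$, extends to an anti-involution of $\cS$. We have $L^*=L$.

\begin{Lemma}\label{l-symbol}
If $A\in\cS\smallsetminus\{0\}$ commutes with $L$, then $\sigma(A)$ is independent of $x$.
\end{Lemma}
\begin{proof}
The derivation $[L,\,\cdot\,]$ raises the order by at most one and induces the derivation $-2\partial_\kappa$ on symbols. This holds on $\cD$, and hence on $\cS$ by the Leibniz rule. Thus $\sigma(A)(\,\cdot\,,\kappa)$ is invariant under translations by $\C\kappa$. Now $X$ has countably many abelian subvarieties. For $\kappa$ outside the tangent spaces of the proper ones, the image of $\C\kappa$ is Zariski dense in $X$. So $\sigma(A)(\,\cdot\,,\kappa)$ is constant for a dense set of $\kappa$.
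\end{proof}

\section{Theta functions and Bloch functions}

A {\em Bloch function} is a nonzero meromorphic function $\psi$ on $V$ such that $\psi(x+\gamma)=\chi(\gamma)\psi(x)$ for some character $\chi\colon\Gamma\to\C^\times$.

\subsection{Spaces of theta functions}
Choose a decomposition $\Gamma=\Gamma'\oplus\Gamma''$ in which $\Gamma'$ is generated by a complex basis of $V$. Let $T\cong(\C^\times)^n$ be the group of characters of $\Gamma$ that are trivial on $\Gamma'$. For $\lambda\in V$ let $e^\lambda$ be the character $\gamma\mapsto e^{(\lambda,\gamma)}$. The map $\lambda\mapsto e^\lambda$ is injective, since $\Gamma$ spans $V$ over $\mathbb R$. Put $\Lambda=\{\lambda\in V\colon e^\lambda\in T\}$. Then $T/e^\Lambda=\operatorname{Pic}^0(X)$ is the dual abelian variety.

Fix a reduced very ample divisor $B'$ on $X$ having no component in common with $D$. Then $B=D+B'$ is ample. Let $\delta$ be an entire function on $V$ with divisor $B$.

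\begin{Definition}
For $t\in T$, let $\Theta(t)$ be the space of meromorphic functions $g$ on $V$ such that $\delta g$ is entire and $g(x+\gamma)=t(\gamma)g(x)$ for all $\gamma\in\Gamma$.
\end{Definition}

This is the space of sections of the twist of $\cO(B)$ by a flat line bundle. Ample line bundles on $X$ have no higher cohomology \cite[Section~16]{Mumford}. Hence the spaces $\Theta(t)$ form a holomorphic vector bundle $\Theta$ on $T$. It has local frames $\theta_i(x,t)$ such that $\delta(x)\theta_i(x,t)$ is holomorphic in $(x,t)$.

The next lemma is the rigidity statement for degree zero, together with its first order version.

\begin{Lemma}\label{l-rigid}\quad
\begin{enumerate}
\item[(i)] If $g\in\Theta(t)$ is entire and nonzero, then $t=e^\lambda$ with $\lambda\in\Lambda$, and $g$ is a multiple of $e^{(\lambda,x)}$.
\item[(ii)] Let $g$ be entire and $g(x+\gamma)=g(x)+c(\gamma)$, where $c\in\Hom(\Gamma,\C)$ vanishes on $\Gamma'$. Then $g$ is constant and $c=0$.
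\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Being $\Gamma'$-periodic, $g$ has a Fourier expansion $\sum_{\lambda\in\Lambda}a_\lambda e^{(\lambda,x)}$. If $a_\lambda\neq0$ then $e^\lambda=t$, and this determines $\lambda$.

(ii) The derivatives of $g$ are entire and periodic, so $g$ is affine. It is $\Gamma'$-periodic and $\Gamma'$ spans $V$, so it is constant.
\end{proof}

\subsection{Vanishing condition}
For $m\geq1$ let
\[
J_m=\{-m,-m+2,\dots,m-2\}\cup\{m,m+1,m+2,\dots\}.
\]

\begin{Definition}
A Laurent series $\sum_j\psi_j(y)z^j$ obeys the {\em vanishing condition along $\pi$} if $\psi_j=0$ for all $j\notin J_{m_\pi}$. We denote by $Q$ the space of meromorphic functions on $V$ that are holomorphic outside $|D|$ and obey the vanishing condition along every hyperplane of $D$.
\end{Definition}

\begin{Lemma}[\cite{C98,CEO}]\label{l-invariance}
The operator $L$ preserves the vanishing condition along $\pi$. In particular $LQ\subset Q$.
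\end{Lemma}
\begin{proof}
The operator $-\partial_z^2+m(m+1)z^{-2}$ sends $z^j$ to $(m+j)(m+1-j)z^{j-2}$. The only $j\in J_m$ with $j-2\notin J_m$ are $-m$ and $m+1$, and for these the coefficient vanishes. The operator $\Delta_\pi$ acts on the coefficients $\psi_j$. The remaining exponents in \eqref{e-locus} are even and non-negative, or at least $2m+1$. Adding such a number preserves $J_m$.
\end{proof}

We now write the vanishing condition in a form that has a limit at infinite momentum.

\begin{Lemma}\label{l-solved}
There are rational numbers $c_{il}$, depending only on $m$, with the following property. Let $g=\sum_{i\geq-m}g_i(y)z^i$, and suppose that $\ep$ and $a=(\kappa,\nu)$ are nonzero. Then $e^{(\kappa,x)/\ep}g$ obeys the vanishing condition along $\pi$ if and only if
\begin{equation}\label{e-solved}
g_i=\sum_{l=0}^{m-1}c_{il}\,(\ep/a)^{l-i}g_l,\qquad i=-m,\dots,-1.
\end{equation}
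\end{Lemma}
\begin{proof}
The condition says that the coefficient of $z^{2j-1-m}$ in $e^{az/\ep}g$ vanishes for $j=1,\dots,m$. Let $p_r(\xi)=\xi(\xi-1)\cdots(\xi-r+1)$, with $p_0=1$. After multiplication by $(2j-1)!\,(\ep/a)^{2j-1}$ these equations read
\[
\sum_{r=0}^{2m-1}p_r(2j-1)\,(\ep/a)^rg_{r-m}=0,\qquad j=1,\dots,m.
\]
The matrix $(p_r(2j-1))$ with $0\leq r<m$ and $1\leq j\leq m$ has a nonzero Vandermonde determinant. Solving for the terms with $r<m$ gives \eqref{e-solved}.
\end{proof}

All exponents $l-i$ in \eqref{e-solved} are positive. Thus at $\ep=0$ the equations say that $g$ has no pole along $\pi$.

\begin{Remark}\label{r-formal}
Both lemmas remain valid, with the same proofs, if $\ep$ is a formal variable and $g$, $\kappa$ are power series in $\ep$ with $a$ invertible. Indeed, each coefficient of $z^j$ in $e^{(\kappa,x)/\ep}g$ is then $e^{(\kappa,y)/\ep}$ times a Laurent series in $\ep$.
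\end{Remark}

\subsection{Formal Bloch functions}
Call a vector $\kappa\neq0$ {\em transversal} if $(\kappa,\nu)\neq0$ for the normals $\nu$ of all hyperplanes of $D$. There are finitely many normal directions, so the transversal vectors define a dense Zariski open subset $U\subset\PP(V)$. Fix a transversal $\kappa$ and put $G=2\partial_\kappa-\ep L$. Then
\begin{equation}\label{e-G}
e^{(\kappa,x)/\ep}G\phi=-\ep\big(L+(\kappa,\kappa)\ep^{-2}\big)\big(e^{(\kappa,x)/\ep}\phi\big).
\end{equation}

\begin{Proposition}\label{p-formal}
There is a formal series $\phi=1+\sum_{j\geq1}\ep^j\phi_j$, whose coefficients are meromorphic functions on $V$ with poles bounded by $D$, such that
\begin{enumerate}
\item[(i)] $G\phi=0$, and $\phi$ obeys \eqref{e-solved} along every hyperplane of $D$;
\item[(ii)] $\phi(x+\gamma)=\exp\big(\sum_{j\geq1}\ep^jc_j(\gamma)\big)\phi(x)$ for some $c_j\in\Hom(\Gamma,\C)$.
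\end{enumerate}
\end{Proposition}

The proof needs two lemmas. We use repeatedly that a function which is holomorphic off $|D|$ and is killed by $\partial_\kappa$ extends holomorphically across $|D|$. This holds because lines of direction $\kappa$ meet $|D|$ in discrete sets.

Let $p\in\pi$ be a smooth point of $|D|$ and $\cO_p$ the ring of holomorphic germs at $p$. Let $Q_p\subset z^{-m}\cO_p[[\ep]]$ be the set of solutions of \eqref{e-solved}.

\begin{Lemma}\label{l-local}
Let $\phi$ be a power series in $\ep$ whose coefficients are meromorphic germs at $p$ with poles only on $\pi$. If $G\phi\equiv0\bmod\ep^{j+1}$, then there is $\Phi\in Q_p$ with $G\Phi=0$ and $\Phi\equiv\phi\bmod\ep^{j+1}$.
\end{Lemma}
\begin{proof}
By \eqref{e-solved}, the regular part of an element of $Q_p$ is arbitrary. It determines the polar part, which is divisible by $\ep$. So taking the regular part is an isomorphism of $\C[[\ep]]$-modules $Q_p\to\cO_p[[\ep]]$ that does not change the constant term in $\ep$.

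By \eqref{e-G} and Remark~\ref{r-formal}, $G$ preserves $Q_p$. Modulo $\ep$ it is the map $2\partial_\kappa\colon\cO_p\to\cO_p$, which is surjective. By successive approximation, every $h\in\cO_p$ with $\partial_\kappa h=0$ is the constant term of some $\Phi_h\in Q_p$ with $G\Phi_h=0$.

Suppose that $\Phi\in Q_p\cap\ker G$ and $\phi-\Phi\equiv\ep^ih\bmod\ep^{i+1}$, with $i\leq j$. Then $\partial_\kappa h=0$, so $h$ is holomorphic, and we may replace $\Phi$ by $\Phi+\ep^i\Phi_h$. Starting from $\Phi=0$, $i=0$, we obtain the claim by induction.
\end{proof}

\begin{Lemma}\label{l-primitive}
Let $f$ be meromorphic on $V$ and holomorphic off $|D|$. Suppose that near each smooth point of $|D|$ the equation $\partial_\kappa\eta=f$ has a meromorphic solution with poles bounded by $D$. Then it has such a solution on all of $V$.
\end{Lemma}
\begin{proof}
Choose linear coordinates $(s,w)\in\C\times\C^{n-1}$ with $\partial_\kappa=\partial/\partial s$. For a dense set of $w$ the line $\C\times\{w\}$ avoids the singular points of $|D|$. For such $w$ all residues of $f(s,w)\,ds$ vanish. The integral over a fixed circle avoiding the poles is continuous in $w$, so the residues vanish for all $w$.

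Cover $\C^{n-1}$ by balls $\Omega$ for which there is $s_\Omega$ with $(\{s_\Omega\}\times\Omega)\cap|D|=\varnothing$. The function
\[
\eta_\Omega(s,w)=\int_{s_\Omega}^sf(s',w)\,ds'
\]
is single valued and holomorphic on $(\C\times\Omega)\smallsetminus|D|$. Near a smooth point of $|D|$ it differs from the given local solution by a function killed by $\partial_\kappa$, which is holomorphic. Thus $\eta_\Omega$ is a section of $\cO(D)$ outside a set of codimension two, and therefore on all of $\C\times\Omega$.

The differences $\eta_\Omega-\eta_{\Omega'}$ are holomorphic functions of $w\in\Omega\cap\Omega'$. Since $H^1(\C^{n-1},\cO)=0$, we can correct each $\eta_\Omega$ by a holomorphic function of $w$ so that they glue.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-formal}]
Suppose that $\phi=1+\dots+\ep^j\phi_j$ and $\chi=\exp(\ep c_1+\dots+\ep^jc_j)$ obey
\begin{equation}\label{e-induction}
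G\phi\equiv0,\qquad\phi(x+\gamma)\equiv\chi(\gamma)\phi(x)\pmod{\ep^{j+1}}.
\end{equation}
This holds for $j=0$. At a smooth point of $|D|$, the coefficient of $\ep^{j+1}$ in the series $\Phi$ of Lemma~\ref{l-local} solves $2\partial_\kappa\eta=L\phi_j$. By Lemma~\ref{l-primitive} there is a global solution $\phi_{j+1}$ with poles bounded by $D$. Then $\phi'=\phi+\ep^{j+1}\phi_{j+1}$ obeys $G\phi'\equiv0\bmod\ep^{j+2}$. Define $b_\gamma$ by
\[
\chi(\gamma)^{-1}\phi'(x+\gamma)-\phi'(x)\equiv\ep^{j+1}b_\gamma(x)\pmod{\ep^{j+2}}.
\]
Since $G$ is periodic, $\partial_\kappa b_\gamma=0$, and so $b_\gamma$ is entire. Moreover $b_{\gamma+\gamma'}(x)=b_\gamma(x)+b_{\gamma'}(x+\gamma)$.

The map from $\Hom(\Gamma,\C)=H^1(X,\C)$ to $H^1(\Gamma,\cO(V))=H^1(X,\cO)$ is surjective \cite[Section~1]{Mumford}. Hence
\[
b_\gamma(x)=c(\gamma)+h(x+\gamma)-h(x)
\]
with $c\in\Hom(\Gamma,\C)$ and $h$ entire. The function $\partial_\kappa h$ is periodic, hence constant. Subtracting a linear function from $h$ and changing $c$ accordingly, we may assume that $\partial_\kappa h=0$. Replace $\phi_{j+1}$ by $\phi_{j+1}-h$ and put $c_{j+1}=c$. Then \eqref{e-induction} holds modulo $\ep^{j+2}$.

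The resulting series obeys $G\phi=0$ and (ii). By Lemma~\ref{l-local} it obeys \eqref{e-solved} modulo every power of $\ep$.
\end{proof}

\section{The Bloch variety}

\subsection{The space of parameters}
A point of $\PP(\Theta)\times\PP(\C\oplus V)$ is a triple $(t,[g],[\ep:\kappa])$ with $g\in\Theta(t)\smallsetminus\{0\}$. If $\ep\neq0$ it defines, up to a constant factor, the Bloch function
\begin{equation}\label{e-psi}
\psi(x)=g(x)e^{(\kappa,x)/\ep}.
\end{equation}
This function is unchanged by the action of $\lambda\in\Lambda$ given by
\[
(t,g,\ep,\kappa)\mapsto\big(te^\lambda,\ ge^{(\lambda,x)},\ \ep,\ \kappa-\ep\lambda\big).
\]
Let $\cP$ be the quotient by $\Lambda$. It is the fiber product of the projectivizations of two holomorphic vector bundles on $\operatorname{Pic}^0(X)$, so it is a smooth projective variety.

The line bundle $\cO(1)$ of $\PP(\C\oplus V)$ descends to $\cP$, and $\ep$ is a section of it. The zero divisor of this section is
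\[
\cP_\infty=(\PP(\Theta)/\Lambda)\times\PP(V).
\]
If $\rho\colon\cP_\infty\to\PP(V)$ is the projection, then
\begin{equation}\label{e-normal}
\cO(\cP_\infty)|_{\cP_\infty}=\rho^*\cO(1).
\end{equation}

The equation $\delta(x)g(x)=0$ defines an effective Cartier divisor $Z$ on $X\times\cP$, which contains no fiber $X\times\{p\}$. The logarithmic derivatives
\begin{equation}\label{e-omega}
\omega_i=\frac{\partial_i\psi}{\psi}=\frac{\partial_ig}{g}+\frac{\kappa_i}{\ep}
\end{equation}
are meromorphic, and hence rational, functions on $X\times\cP$. Their poles lie on $Z$, $B\times\cP$ and $X\times\cP_\infty$.

\subsection{The divisor at infinity}
Let $W\subset\cP\smallsetminus\cP_\infty$ be the set of points where $\psi\in Q$. It is defined by the absence of poles of $g$ along $B'$ and by the vanishing condition. After multiplication by powers of $\ep$, these equations are holomorphic in $t$, linear in $g$, and homogeneous polynomials in $(\ep,\kappa)$. Thus the closure $\overline W\subset\cP$ is an analytic set. By Chow's theorem it is algebraic.

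For $[\kappa]\in U$ let $p_\kappa\in\cP_\infty$ be the point with $t=1$, $g=1$, and last coordinate $[0:\kappa]$.

\begin{Proposition}\label{p-Y}
There is an irreducible component $Y$ of $\overline W$, of dimension $n$, with the following properties.
\begin{enumerate}
\item[(i)] Let $Y_\infty$ be the Cartier divisor $\ep=0$ on $Y$. Then $\rho\colon Y_\infty\to\PP(V)$ is an isomorphism of schemes over $U$, with inverse $[\kappa]\mapsto p_\kappa$. The variety $Y$ is smooth at the points $p_\kappa$.
\item[(ii)] There is a rational function $E$ on $Y$ such that $L\psi=E\psi$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Near a point of $\rho^{-1}(U)$, consider the system consisting of \eqref{e-solved}, for all $\pi$, and of the condition that $\delta g$ vanishes on $B'$. We call it the {\em boundary system}. We evaluate its equations at the smooth points of the support of $B$, and so view it as a family of holomorphic equations on an open subset of $\cP$. By Lemma~\ref{l-solved}, its solutions with $\ep\neq0$ are the points of $W$. At $\ep=0$ it does not involve $\kappa$, and it says that $g$ is entire.

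We first show that $p_\kappa\in\overline W$. Let $\phi$ be the series of Proposition~\ref{p-formal} and $\chi$ its multiplier. There is a unique $\lambda(\ep)\in\ep V[[\ep]]$ such that $t(\ep)=\chi e^{-\lambda(\ep)}$ is trivial on $\Gamma'$. Put
\[
g=e^{-(\lambda(\ep),x)}\phi,\qquad\kappa(\ep)=\kappa+\ep\lambda(\ep).
\]
Then $g$ has multiplier $t(\ep)$. Let $\theta_i$ be a frame of $\Theta$ near $t=1$. We claim that
\[
g=\sum_ia_i(\ep)\theta_i(x,t(\ep)),\qquad a_i\in\C[[\ep]].
\]
Indeed, for any choice of the $a_i$, the first nonzero coefficient of the difference of the two sides lies in $\Theta(1)$. So the $a_i$ can be found order by order.

Thus $(t(\ep),[g],[\ep:\kappa(\ep)])$ is a formal arc in $\cP$ through $p_\kappa$. Since $e^{(\kappa(\ep),x)/\ep}g=e^{(\kappa,x)/\ep}\phi$, it satisfies the boundary system, by Remark~\ref{r-formal}. Suppose that $p_\kappa\notin\overline W$. Then $\ep$ vanishes on all solutions of the boundary system near $p_\kappa$. Locally this set of solutions is cut out by finitely many of the equations. By the analytic Nullstellensatz, a power of $\ep$ lies in the ideal they generate. It would then vanish on the arc, which is false.

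The set $\{p_\kappa\colon[\kappa]\in U\}$ is irreducible, so it lies in an irreducible component $Y$ of $\overline W$. We give $Y$ its reduced structure. It is not contained in $\cP_\infty$, and the boundary system holds on $Y$ by continuity.

By Lemma~\ref{l-rigid}(i), the condition that $g$ is entire has a single solution in $\PP(\Theta)/\Lambda$, namely $t=1$, $g=1$. A tangent vector to the space of solutions is given by $t=1+\zeta c$, $g=1+\zeta\dot g$ with $\zeta^2=0$. Here $\dot g$ is entire, $c$ vanishes on $\Gamma'$, and $\dot g(x+\gamma)=\dot g(x)+c(\gamma)$. By Lemma~\ref{l-rigid}(ii) this tangent vector is zero. So the solution is a reduced point.

It follows that, over $U$, the scheme $Y_\infty$ is a closed subscheme of the reduced scheme $\{p_\kappa\}\cong U$. It contains all points $p_\kappa$, so the two are equal. As $Y_\infty$ is a Cartier divisor, $Y$ is smooth of dimension $n$ at these points. This proves (i).

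The boundary system is linear in $g$, and at $(1,[0:\kappa])$ its space of solutions is one-dimensional. By semicontinuity it is at most one-dimensional for nearby $(t,[\ep:\kappa'])$. Let $\psi$ correspond to a point of $Y\smallsetminus Y_\infty$ near $p_\kappa$. By Lemma~\ref{l-invariance}, $L\psi$ lies in $Q$, and it has the same multiplier as $\psi$. So it is a multiple of $\psi$. Therefore the rational function $L\psi/\psi=u-\sum(\partial_i\omega_i+\omega_i^2)$ on $X\times Y$ is independent of $x$. This proves (ii).
\end{proof}

Let $F=\C(Y)$, and let $R=\bigcup_{d\geq0}H^0(Y,\cO(dY_\infty))\subset F$ be the ring of regular functions on $Y\smallsetminus Y_\infty$.

\begin{Corollary}\label{c-big}
The field of fractions of $R$ is $F$.
\end{Corollary}
\begin{proof}
The divisor $Y_\infty$ is effective, and by \eqref{e-normal} its restriction to itself is nef. So it is nef. By the projection formula and Proposition~\ref{p-Y}(i),
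\[
(Y_\infty^n)=\int_{Y_\infty}\rho^*c_1(\cO(1))^{n-1}=1.
\]
A nef divisor with positive top self-intersection on a projective variety is big, and some multiple of a big divisor is linearly equivalent to the sum of a very ample and an effective divisor \cite[Section~2.2]{Laz}. Hence the ratios of sections of some $\cO(dY_\infty)$ generate $F$.
\end{proof}

\section{The algebra of commuting operators}

In this section we construct the commuting operators from functions on $Y$. We write $\psi_p$ for the Bloch function \eqref{e-psi} attached to $p\in Y\smallsetminus Y_\infty$.

\begin{Theorem}\label{th-main}
Let $L$ be a generalized Lam\'e operator and let $\cA$ be its centralizer in $\cD$.
\begin{enumerate}
\item[(i)] The algebra $\cA$ is commutative. The coefficients of its elements are holomorphic outside $|D|$. Their principal symbols are independent of $x$ and generate the field $\C(\kappa_1,\dots,\kappa_n)$.
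\item[(ii)] The functions $\psi_p$ are joint eigenfunctions of $\cA$. Taking eigenvalues identifies the field of fractions of $\cA$ with $\C(Y)$.
\item[(iii)] The operator $L$ is algebraically integrable. The operators in Definition~\ref{def-ai} can be chosen so that the generic joint eigenspace of $L_1,\dots,L_n$ has a basis of Bloch functions $\psi_p$.
\end{enumerate}
\end{Theorem}

In Sections~\ref{ss-module} and~\ref{ss-centralizer} we identify $F$ with the centralizer of $L$ in $\cS$. In Section~\ref{ss-denominators} we pass from $\cS$ to $\cD$. The proof is completed in Section~\ref{ss-proof}.

\subsection{The Baker--Akhiezer module}\label{ss-module}
Let $\FF=\C(X\times Y)$. It contains $K$ and $F$, and $F$ is the common kernel of the $\partial_i$. Let $\FF\psi$ be the one-dimensional vector space over $\FF$ with basis vector $\psi$. It is a $\cD$-module by the rule
\[
\partial_i(h\psi)=(\partial_ih+\omega_ih)\psi.
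\]
This action commutes with multiplication by $F$.

Identify $U$ with an open subset of $Y_\infty$ by Proposition~\ref{p-Y}. For $h\in\FF\smallsetminus\{0\}$, let $\deg h\in\Z$ be the order of the pole of $h$ along $X\times U$. Let $\sigma(h)$ be the restriction of $\ep^{\deg h}h$ to $X\times U$. It is a homogeneous element of $K(\kappa_1,\dots,\kappa_n)$ of degree $\deg h$. We put $\deg0=\ord0=-\infty$.

The local ring of $Y$ at the generic point of $U$ has residue field $\C(\PP(V))$, and $\ep$ vanishes there to first order. So every nonzero homogeneous element of $\C(\kappa_1,\dots,\kappa_n)$ is $\sigma(f)$ for some $f\in F$.

We have $\deg\partial_ih\leq\deg h$, and by \eqref{e-omega}, $\deg\omega_i=1$ and $\sigma(\omega_i)=\kappa_i$. Therefore, for nonzero $P\in\cD$ and $h\in\FF$,
\begin{equation}\label{e-degree}
P(h\psi)=h'\psi\quad\Longrightarrow\quad\deg h'=\ord P+\deg h,\qquad\sigma(h')=\sigma(P)\sigma(h).
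\end{equation}
In particular $\FF\psi$ is a torsion free $\cD$-module.

Let $Y_K$ be the generic fiber of $X\times Y\to X$, a projective variety over $K$. We keep the notation $Z$, $Y_\infty$ for the induced Cartier divisors on it.

\begin{Definition}
The {\em Baker--Akhiezer module} is $M=\bigcup_{d\geq0}M_d$, where
\[
M_d=H^0\big(Y_K,\cO(Z+dY_\infty)\big)\,\psi\subset\FF\psi.
\]
\end{Definition}

Thus $h\psi\in M_d$ if and only if, in local trivializations, $\ep^dgh$ is holomorphic on $X'\times Y$ for some dense Zariski open $X'\subset X$. Since $Z$ is effective, $R\psi\subset M$.

\begin{Proposition}\label{p-module}
The space $M$ is a finitely generated $\cD$-module, and $\dim_KM_d\leq d^n/n!+O(d^{n-1})$.
\end{Proposition}
\begin{proof}
By \eqref{e-omega},
\begin{equation}\label{e-derivative}
\ep^{d+1}g\,(\partial_ih+\omega_ih)=(\ep\partial_i+\kappa_i)\big(\ep^dgh\big).
\end{equation}
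Hence $\partial_iM_d\subset M_{d+1}$.

Let $\mathcal G=\rho_*\big(\cO(Z)|_{Y_\infty}\big)$, a coherent sheaf on the projective space $\PP(V)_K$. By Proposition~\ref{p-Y}(i) it has generic rank one. By \eqref{e-normal}, restricting $\ep^dgh$ to $Y_\infty$ gives an injection
\[
\bigoplus_{d\geq1}M_d/M_{d-1}\hookrightarrow\bigoplus_{d\geq1}H^0\big(\PP(V)_K,\mathcal G(d)\big).
\]
By \eqref{e-derivative} it takes $\partial_i$ to multiplication by $\kappa_i$.

By Serre's theorem, the right-hand side is a finitely generated graded module over $K[\kappa_1,\dots,\kappa_n]$, and it has rank one. So the left-hand side is finitely generated of rank at most one. Since $M_0$ is finite dimensional over $K$, both claims follow.
\end{proof}

Being torsion free, $\FF\psi$ embeds in the left $\cS$-vector space $\cS\otimes_{\cD}\FF\psi$. The field $F$ acts on this space by $\cS$-linear maps. Let $\cS\psi$ be the line spanned by $\psi$. By \eqref{e-degree}, for nonzero $A\in\cS$ and $h\in\FF$,
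\begin{equation}\label{e-compare}
A\psi=h\psi\quad\Longrightarrow\quad\ord A=\deg h,\qquad\sigma(A)=\sigma(h).
\end{equation}

\begin{Corollary}\label{c-fractions}\quad
\begin{enumerate}
\item[(i)] For every $f\in F$ there is a unique $\hat f\in\cS$ with $\hat f\psi=f\psi$. The map $f\mapsto\hat f$ is a homomorphism of $\C$-algebras, and $\hat E=L$.
\item[(ii)] There is a nonzero $b\in\cD$ such that $\hat fb\in\cD$ for all $f\in R$.
\end{enumerate}
\end{Corollary}
\begin{proof}
Let $\xi\in M_e$ be nonzero, and let $\cD_d$ be the space of operators of order at most $d$. The subspaces $\cD_d\xi$ and $\cD_d\psi$ of $M_{d+e}$ both have dimension $\binom{d+n}{n}$ over $K$. By Proposition~\ref{p-module} they intersect non-trivially for large $d$. Thus $M\subset\cS\psi$.

In particular $R\psi\subset\cS\psi$. So every nonzero element of $R$ maps the line $\cS\psi$ onto itself. By Corollary~\ref{c-big}, $F$ preserves this line, which defines $\hat f$. The map is linear, and it is multiplicative because $f'f\psi=f'\hat f\psi=\hat f\hat f'\psi$. We have $\hat E=L$ by Proposition~\ref{p-Y}(ii).

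Write a finite set of generators of $M$ as $P_jb^{-1}\psi$, with $P_j,b\in\cD$. Then $M\subset\cD b^{-1}\psi$, and (ii) follows.
\end{proof}

\subsection{The centralizer in the skew field}\label{ss-centralizer}

\begin{Proposition}\label{p-centralizer}
The centralizer of $L$ in $\cS$ is $\{\hat f\colon f\in F\}$.
\end{Proposition}
\begin{proof}
Every $\hat f$ commutes with $\hat E=L$. Conversely, let $A\neq0$ commute with $L$. By Lemma~\ref{l-symbol}, $\sigma(A)=\sigma(f)$ for some $f\in F$. By \eqref{e-compare}, $A-\hat f$ has smaller order than $A$, and it again commutes with $L$. Repeating this, we find for every $N$ an $f_N\in F$ with $\ord(A-\hat f_N)\leq-N$.

Write $A=P^{-1}P'$ with $P,P'\in\cD$, and define $h\in\FF$ by $P'\psi=h\cdot P\psi$. Then
\[
P(A-\hat f_N)\psi=(h-f_N)\cdot P\psi.
\]
By \eqref{e-compare}, $\deg(h-f_N)\leq-N$. Hence $\partial_ih=\partial_i(h-f_N)$ has degree at most $-N$ for every $N$, and so it vanishes. Thus $h\in F$. Then $P'\psi=P\hat h\psi$, so that $A=\hat h$.
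\end{proof}

\begin{Corollary}\label{c-adjoint}
There is an automorphism $f\mapsto f^*$ of $F$ over $\C$ such that $\widehat{f^*}=(\hat f)^*$.
\end{Corollary}
\begin{proof}
Since $L^*=L$, the anti-involution $*$ preserves the centralizer of $L$, which is commutative.
\end{proof}

\subsection{Removing the denominators}\label{ss-denominators}
Let $S=K\otimes_\C F$, a subring of $\FF$ with field of fractions $\FF$. Let $\widetilde M$ consist of all $h\psi$ such that $h$ is a section of $\cO(Z)$ on $X'\times Y'$, for some dense Zariski open sets $X'\subset X$, $Y'\subset Y$. This is the module of sections of a line bundle on $\operatorname{Spec}S$, so it is finitely generated over $S$. It contains $\psi$. It is stable under the $\partial_i$ by \eqref{e-derivative}, since we may take $Y'$ disjoint from $Y_\infty$.

\begin{Lemma}\label{l-simple}
The only nonzero subspace of $\widetilde M$ stable under $\cD$ and $F$ is $\widetilde M$ itself.
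\end{Lemma}
\begin{proof}
Let $M'$ be such a subspace, and let $I=\{s\in S\colon s\widetilde M\subset M'\}$. This is an ideal of $S$. It is nonzero, because $\widetilde M$ is a finitely generated submodule of $\FF\psi$ and $M'\neq0$. It is stable under the $\partial_i$, because $(\partial_is)\xi=\partial_i(s\xi)-s\,\partial_i\xi$.

Choose a nonzero element $s=\sum_{j=1}^rc_j\otimes f_j$ of $I$ with $r$ minimal. We may assume that $c_1=1$. Then $\partial_is$ is a shorter sum, so $\partial_is=0$ for all $i$. Thus $s\in F$, so $s$ is invertible and $I=S$.
\end{proof}

\begin{Proposition}\label{p-denominators}
The ring $R_0=\{f\in F\colon\hat f\in\cD\}$ has field of fractions $F$.
\end{Proposition}
\begin{proof}
Let $R^*=\{f^*\colon f\in R\}$. By Corollaries~\ref{c-big} and~\ref{c-adjoint} it is a ring with field of fractions $F$. Taking adjoints in Corollary~\ref{c-fractions}(ii), we get $b^*\hat f\in\cD$ for all $f\in R^*$. Therefore
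\[
f\cdot b^*\psi=b^*\hat f\psi\in\cD\psi,\qquad f\in R^*.
\]
So $J=\sum_{f\in R^*}f\cdot\cD b^*\psi$ is a nonzero $\cD$-submodule of $\cD\psi$, and it is stable under $R^*$.

By Lemma~\ref{l-simple}, the span of $J$ over $F$ is $\widetilde M$, which contains $\psi$. Clearing denominators, we find a nonzero $a\in R^*$ with $a\psi\in J$. Then $aR^*\psi\subset J\subset\cD\psi$, that is, $aR^*\subset R_0$. Ratios of elements of $aR^*$ exhaust $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-main}}\label{ss-proof}
By Proposition~\ref{p-centralizer}, $f\mapsto\hat f$ is an isomorphism $R_0\to\cA$. So $\cA$ is commutative. For $f\in R_0$, the identity $\hat f\psi=f\psi$ specializes to $\hat f\psi_p=f(p)\psi_p$ for generic $p$. By continuity, $\hat f\psi_p$ is proportional to $\psi_p$ for all $p\in Y\smallsetminus Y_\infty$. With Proposition~\ref{p-denominators} this proves (ii).

The symbols of elements of $\cA$ are independent of $x$ by Lemma~\ref{l-symbol}. Each $\kappa_i$ is $\sigma(f)$ for some $f\in F$. By Proposition~\ref{p-denominators} and \eqref{e-compare}, it is thus a ratio of two such symbols.

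Next let $P\in\cA$ have full symbol $\sum_jq_j(x,\kappa)$, with $q_j$ homogeneous of degree $j$ in $\kappa$. The equation $[L,P]=0$ expresses $\partial_\kappa q_j$ as a differential polynomial in $u$ and the $q_l$ with $l>j$. If $q_j$ has a pole along a hypersurface, then so does $\partial_\kappa q_j$ for generic $\kappa$. By descending induction on $j$, all $q_j$ are holomorphic outside $|D|$. This proves (i).

It remains to prove (iii). By (i), we can choose $f_1=E,f_2,\dots,f_n\in R_0$ such that the operators $L_i=\hat f_i$ have algebraically independent symbols. Then $f_1,\dots,f_n$ are algebraically independent, and $F$ is a finite extension of $\C(f_1,\dots,f_n)$. This extension is generated by finitely many elements of $R_0$. A generic linear combination of them over $\C$ is a primitive element $f_0\in R_0$. Put $L_0=\hat f_0$.

The ring $R_1=\C[f_0,\dots,f_n]$ is the coordinate ring of an irreducible hypersurface
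\[
\Sigma=\{r(E_0,E_1,\dots,E_n)=0\}\subset\C^{n+1},
\]
which is birational to $Y$. We have $r(L_0,\dots,L_n)=0$.

We claim that for generic $e\in\Sigma$ the local solutions of $L_i\phi=e_i\phi$, $i=0,\dots,n$, form a line. The function $\psi_p$, where $p\in Y$ corresponds to $e$, is a nonzero solution. Since $\FF$ is the field of fractions of $K\otimes R_1$, we can write
\[
\omega_i=s_i/s,\qquad s=\sum_jc_j\otimes a_j\neq0,\qquad s_i=\sum_jc_{ij}\otimes a_j,
\]
with $c_j,c_{ij}\in K$ and $a_j\in R_1$. The operator $\sum_jc_j\partial_i\hat a_j-\sum_jc_{ij}\hat a_j$ sends $\psi$ to $(s\omega_i-s_i)\psi=0$. By \eqref{e-degree} it is the zero operator. Each $\hat a_j$ is a polynomial in $L_0,\dots,L_n$, so every solution $\phi$ obeys
\[
s(x,e)\,\partial_i\phi=s_i(x,e)\,\phi,\qquad i=1,\dots,n.
\]
For generic $e$ the function $s(\,\cdot\,,e)$ is nonzero, and these equations determine $\phi$ up to a constant factor. This proves the claim.

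The exceptional points $e$ lie in a subvariety of dimension less than $n$. So for generic $(E_1,\dots,E_n)$ the polynomial $r(\,\cdot\,,E_1,\dots,E_n)$ has simple roots, and the claim applies to each of them. On the space of local solutions of $L_i\phi=E_i\phi$, $i=1,\dots,n$, the operator $L_0$ is annihilated by this polynomial. That space is therefore the direct sum of the eigenspaces of $L_0$, one for each root. Each of them is spanned by a Bloch function $\psi_p$. This proves (iii). \qed

\end{document}
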